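\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ \nopagebreak}

\title[Surface subgroups from Haar measure]{Nearly Fuchsian surface subgroups from the invariance of Haar measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kahn and Wright proved that a noncocompact lattice $\Gamma<\PSL_2(\C)$ contains, for every $K>1$, a ubiquitous collection of closed $K$-quasi-Fuchsian surface subgroups. We give a short proof that uses no mixing, pants or umbrellas, and that applies equally to cocompact lattices. Following Bowen, we imitate the action of a Fuchsian group on $\Gamma\backslash\PSL_2(\C)$ by permutations of a finite set. The new step is a way to restore the surface relation using spare handles.
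\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\head{Main result.}
Let $\Gamma$ be a lattice in $G=\PSL_2(\C)$. A subgroup of $\Gamma$ is a \emph{$K$-quasi-Fuchsian surface subgroup} if a $K$-quasiconformal homeomorphism of $\partial\HH^3$ conjugates it to the Fuchsian group of a closed surface. A collection of such subgroups is \emph{ubiquitous} if, whenever two planes $\Pi,\Pi'\subset\HH^3$ are at positive distance, some member has a limit set that lies between $\partial\Pi$ and $\partial\Pi'$ and separates them. We give a new proof of the following theorem.

\begin{theorem}\label{main}
For every lattice $\Gamma<\PSL_2(\C)$ and every $K>1$, the $K$-quasi-Fuchsian surface subgroups of $\Gamma$ form a ubiquitous collection.
\end{theorem}

\head{Related results.}
The cocompact case is due to Kahn and Markovic \cite{KM}, who glue pairs of pants that are equidistributed by exponential mixing. The noncocompact case is the main theorem of Kahn and Wright \cite{KW}. They add two further kinds of building block, hamster wheels and umbrellas, to make up for the failure of equidistribution in the cusps. Their construction is also the one used in recent work such as \cite{HRW}. Without control of $K$, existence in the cusped case is due to Masters and Zhang \cite{MZ1,MZ2}, with another proof by Baker and Cooper \cite{BC}, and ubiquity is due to Cooper and Futer \cite{CF}. We use none of these results.

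The work closest to ours in method is Bowen's \cite{Bowen}. He showed that every convex cocompact free subgroup of $G$ has a finite index subgroup that can be perturbed into $\Gamma$, and he asked whether his method extends to surface groups. Theorem \ref{finite closed} below is such an extension.

\head{Finding free subgroups.}
Bowen's idea is as follows. A subgroup $\Lambda<G$ acts on $\Gamma\backslash G$ by right translation, preserving Haar measure. Cut $\Gamma\backslash G$ into small cells. The masses that the generators carry from cell to cell solve a system of linear equations with integer coefficients. A rational solution gives a \emph{finite model}: a finite set of points, permuted by the generators in a way that approximates right translation. If $\Lambda$ is free, these permutations define an action, and the stabilizer of a point is the subgroup one wants.

\head{The surface relation.}
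If $\Lambda$ is a surface group, the relator returns each point of the model to its own cell, but perhaps not to itself. Some errors of this kind are easy to repair. Suppose that the two generators of one handle permute a finite family of small sets, and that the error preserves each of these sets. Then, after taking two copies of the model, we can cancel the error by changing these two generators within the sets (Lemma \ref{finite handle}). Right translations permute no such family. They do so once we compose them with suitable \emph{shuffles}, that is, measure-preserving maps that preserve every cell. But this breaks the relation already for the action on $\Gamma\backslash G$.

\head{Absorption.}
The main point of the paper is that, on a measure space, other handles can absorb this error. We enlarge the space to $\Gamma\backslash G\times U$, where $U$ is a small ball about $1\in G$. One handle can absorb the map $\Phi(x,u)=(xu,u)$, by the implicit function theorem. One handle can also absorb any map that changes only $u$, by pushing the error out to infinity along a tree. Finally, every shuffle is a word of length eight in $\Phi^{\pm1}$ and maps that change only $u$. So a fixed number of handles suffices, however small the cells are.

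\head{The cusps.}
To get a finite model we need only know that almost every perturbed plane visits each horoball in a bounded set. This follows from the Borel--Cantelli lemma, because discs in $\HH^2$ grow like $e^t$ while the volume of a cusp decays like $e^{-2t}$. The same two exponents compete in the key estimate of \cite{KW}.

\head{Existing technology.}
The notion of perturbation and the construction of finite models, including the treatment of a whole cusp visit as one piece, are Bowen's \cite[\S\S2--5]{Bowen}. We add control of the relator and of the weights. Lemma \ref{horizontal} is a familiar fact about representation varieties \cite{Goldman}. Lemma \ref{vertical} is a form of Gaboriau's theorem that a commutator generates a measure free factor \cite{Gaboriau}, and its proof follows the construction of one-ended forests; see \cite{CGMT}. Lemma \ref{finite handle} is a version of a well-known lemma on coverings \cite[Lemma 3.2]{Neumann}. The appendix uses the normal flow of a surface of small curvature, as in \cite{Epstein}. We prove all of these in the form needed. As far as we know, Lemma \ref{factor}, Theorem \ref{absorption}, and their use in Section \ref{sec:closing} are new.

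\head{Organization.}
Section \ref{sec:systems} gives the definitions and states a local to global theorem, whose proof is in the appendix. Section \ref{sec:models} constructs finite models. Section \ref{sec:absorption} proves the Absorption Theorem, and Section \ref{sec:closing} deduces Theorem \ref{main}.

\section{Good and closed systems}\label{sec:systems}

\subsection{Conventions}
Fix a lattice $\Gamma<G$, possibly with torsion, and a point $o\in\HH^2\subset\HH^3$. Give $G$ a left-invariant Riemannian metric $d$ for which $x\mapsto xo$ is $1$-Lipschitz. Haar measure on $G$ is bi-invariant, and we normalize it so that $\Gamma\backslash G$ has mass $1$. Sets and maps are measurable, and null sets are discarded without comment. We will use that nonatomic standard measure spaces of equal finite mass are isomorphic.

Fix the Fuchsian group $\Lambda<\PSL_2(\R)$ of a closed surface of genus $g\ge66$, with standard generators and relator
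\[
S=\{a_1,b_1,\dots,a_g,b_g\},\qquad r=[a_1,b_1]\cdots[a_g,b_g],
\]
where $[a,b]=aba^{-1}b^{-1}$. Let $F$ be the free group on $S$. Permutations and measure-preserving transformations act on the right, so $AB$ means first $A$ and then $B$.

\subsection{Cells}\label{sec:cells}
Put $m=1+\max_{s\in S}d(o,so)$. Choose a $\Gamma$-invariant family of open horoballs, one at each parabolic fixed point, any two of which are more than $(8g+3)m$ apart. (The family is empty if $\Gamma$ is cocompact.) By shrinking the horoballs we can make them miss any given compact set. Call $x\in G$ \emph{high} if $xo$ lies in one of them, and \emph{low} otherwise. The low points have compact image in $\Gamma\backslash G$.

Let $\delta>0$. Take a locally finite cover of $\Gamma\backslash G$ by injective images of balls of diameter at most $\delta$. Make these sets disjoint, split each into its high and low parts, discard the null parts, and lift the others to their balls. The lifts partition a fundamental domain $D$ for $\Gamma$ in $G$. We call them and their $\Gamma$-translates \emph{cells}. Every cell has positive measure and diameter at most $\delta$, and is either high or low. A bounded set meets finitely many cells, and $D$ contains finitely many low cells. Choose a point in each cell, $\Gamma$-equivariantly, and call it the \emph{center}.

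\subsection{Systems}
A \emph{system} is a set $Z$ with a right action of $F$, together with maps $p\colon Z\to G$ and $c\colon Z\times S\to\Gamma$. We extend the action and the \emph{position} $p$ to $\Gamma\times Z$ by
\[
(\gamma,z)\cdot s=(\gamma\,c(z,s),\,z\cdot s),\qquad p(\gamma,z)=\gamma\,p(z).
\]
For $\omega\in F$, define $c(z,\omega)$ by $(1,z)\cdot\omega=(c(z,\omega),z\cdot\omega)$. The system is
\begin{itemize}
\item \emph{$\e$-good} if $d\bigl(c(z,s)p(z\cdot s),\,p(z)s\bigr)\le\e$ for all $z\in Z$ and $s\in S$;
\item \emph{closed} if $r$ acts trivially on $\Gamma\times Z$, so that $\Lambda$ acts;
\item a \emph{Haar system} if $Z$ is a standard probability space, $F$ preserves its measure $\mu$, and $p$ carries $\mu$ to Haar measure on $D$.
\end{itemize}
For example, right translation on $G=\Gamma\times D$ makes $D$ a closed $0$-good Haar system, which we call the \emph{standard system}. Our goal is a closed $\e$-good system that is finite.

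\subsection{Good closed systems are nearly Fuchsian}
An \emph{$\e$-perturbation} is a map $\phi\colon\Lambda\to G$ such that $d(\phi(\lambda s),\phi(\lambda)s)\le\e$ for all $\lambda\in\Lambda$ and $s\in S$. In a closed $\e$-good system, every $\tilde z\in\Gamma\times Z$ gives an $\e$-perturbation $\lambda\mapsto p(\tilde z\cdot\lambda)$. The next theorem is proved in the appendix.

\begin{theorem}\label{straighten}
For every $\theta>0$ there is an $\e>0$ with the following property. For every $\e$-perturbation $\phi$ there is an orientation-preserving $(1+\theta)$-bilipschitz diffeomorphism $f$ of $\HH^3$ such that:
\begin{enumerate}
\item $d(f(\lambda o),\phi(\lambda)o)\le\theta$ for all $\lambda\in\Lambda$.
\item If $\lambda_0\in\Lambda$ and $\gamma\in G$ satisfy $\phi(\lambda_0\lambda)=\gamma\phi(\lambda)$ for all $\lambda$, then $f\circ\lambda_0=\gamma\circ f$.
\item The extension of $f$ to $\partial\HH^3$ is $(1+\theta)$-quasiconformal, and $\phi(1)^{-1}\circ f$ moves each point of $\partial\HH^3$ by at most $\theta$ in the visual metric at $o$.
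\end{enumerate}
\end{theorem}

Fix a value $\e_0\le1$ of $\e$ that works for $\theta=1/4$.

\section{Cusps and finite models}\label{sec:models}

Throughout this section $Z$ is a closed $\e_0$-good Haar system. For $z\in Z$ we write $\phi_z(\lambda)=p((1,z)\cdot\lambda)$.

\subsection{Visits to a horoball}

\begin{lemma}\label{visits}
For almost every $z\in Z$, each of the chosen horoballs contains $\phi_z(\lambda)o$ for only finitely many $\lambda\in\Lambda$.
\end{lemma}

\begin{proof}
Let $h$ be the distance to the orbit $\Gamma o$, and let $|\lambda|=d(o,\lambda o)$. The part of $\Gamma\backslash\HH^3$ where $h>t$ has volume $O(e^{-2t})$, and there are $O(e^t)$ elements $\lambda$ with $|\lambda|\le t$. For each $\lambda$, the point $\Gamma\phi_z(\lambda)=\Gamma p(z\cdot\lambda)$ is distributed according to Haar measure. Therefore
\[
\sum_{\lambda\in\Lambda}\mu\bigl\{z: h(\phi_z(\lambda)o)>\tfrac23|\lambda|\bigr\}
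=O\Bigl(\sum_{\lambda\in\Lambda}e^{-4|\lambda|/3}\Bigr)<\infty .
\]
By Borel--Cantelli, almost every $z$ satisfies $h(\phi_z(\lambda)o)\le\frac23|\lambda|$ for all but finitely many $\lambda$.

Fix such a $z$, and let $f$ be the $\frac54$-bilipschitz map that Theorem \ref{straighten} gives for $\phi_z$. Suppose the horoball based at $\xi$ contains $\phi_z(\lambda)o$ for infinitely many $\lambda$. These points leave every compact set, so they converge to $\xi$. Hence $\xi=f(\zeta)$ for some $\zeta\in\partial\HH^2$. As $\Lambda$ is cocompact, there are points $\lambda_jo\to\zeta$ within bounded distance of a geodesic ray. By the Morse lemma, the points $\phi_z(\lambda_j)o$ are within bounded distance of a ray to $\xi$. That ray goes straight out a cusp, so
\[
h(\phi_z(\lambda_j)o)\ge d(o,\phi_z(\lambda_j)o)-O(1)\ge\tfrac45|\lambda_j|-O(1).
\]
This contradicts the choice of $z$.
\end{proof}

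\subsection{Finite models}
The \emph{basic label} of $z\in Z$ records the cell containing $p(z)$ and, for each $s\in S$, the element $c(z,s)$ and the cell containing $p(z\cdot s)$. A \emph{labeling} $\ell$ of $Z$ consists of the basic label and, optionally, further data taking finitely many values. A label, or a point carrying it, is called high or low according to the cell of $p(z)$. There are countably many labels. Only finitely many are low, since $c(z,s)p(z\cdot s)$ lies in a bounded set when $z$ is low.

\begin{theorem}\label{model}
For every labeling $\ell$ of $Z$ there are a finite $F$-set $V$, an assignment of a label $\ell(v)$ to each $v\in V$, and a number $w>0$, such that:
\begin{enumerate}
\item For each $v\in V$ there is a $z\in Z$ with $\ell(v\cdot\omega)=\ell(z\cdot\omega)$ for all $\omega\in F$ of length at most $4g$.
\item If $v$ is high, then $v\cdot r=v$.
\item For every label $l$ we have $w\,\#\{v:\ell(v)=l\}\le\mu\{z:\ell(z)=l\}$. If $l$ is low, the left side is at least half of the right side.
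\end{enumerate}
\end{theorem}

\begin{proof}
The \emph{type} $\tau(z)$ of $z$ is the function $\omega\mapsto\ell(z\cdot\omega)$ on words of length at most $4g$. Consider the graph on $Z$ with an edge named $s$ from $z$ to $z\cdot s$, for each $s\in S$. Cut this edge at its midpoint if $\tau(z)$ and $\tau(z\cdot s)$ take only low values, and give both halves the \emph{mark} $(\tau(z),s,\tau(z\cdot s))$. There are finitely many marks. We call the components of the cut graph \emph{pieces}.

We claim that almost every piece is finite. Pull the cuts back to the Cayley graph of $\Lambda$ by $\lambda\mapsto z\cdot\lambda$. The component $B$ of $1$ maps onto the piece of $z$. If $B$ has more than one vertex, each of its vertices is within $4g+1$ edges of some $\lambda$ for which $\phi_z(\lambda)o$ lies in a horoball. For adjacent vertices, the two points of $\HH^3$ so obtained are at most $(8g+3)m$ apart, so they lie in the same horoball. Thus one horoball serves for all of $B$, and Lemma \ref{visits} proves the claim.

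Up to isomorphisms preserving types, directed edge names and marks, there are countably many finite pieces. Identify each piece, measurably, with a fixed representative $P$ of its class. Since $F$ preserves $\mu$, the points corresponding to a given vertex of $P$ form a set whose measure $\mu_P$ does not depend on the vertex. We discard the classes with $\mu_P=0$. Let $\partial P$ be the integer vector that lists, for each mark, the number of outgoing half-edges of $P$ with that mark minus the number of incoming ones. Using invariance of $\mu$ again, we get
\[
\sum_P\mu_P\,\partial P=0 ,
\]
and the sum converges absolutely because $\mu$ is finite.

Choose a finite set $\cP_0$ of classes whose vectors $\partial P$ span the same space as all the $\partial P$, and whose pieces contain at least $3/4$ of the measure of each low label. If $\cP\supset\cP_0$ is a large finite set, then $\sum_{P\in\cP}\frac56\mu_P\,\partial P$ is as small as we like, so we can make it vanish by slightly changing the coefficients indexed by $\cP_0$. Hence the equation $\sum_{P\in\cP}t_P\,\partial P=0$ has a solution with
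\[
\tfrac23\mu_P<t_P<\mu_P\qquad(P\in\cP).
\]
The equation has integer coefficients, so we may take the $t_P$ to be rational. Write $t_P=wn_P$ with $w>0$ and integers $n_P$. Take $n_P$ copies of each $P\in\cP$, and join the outgoing half-edges bijectively to incoming ones with the same mark. Each vertex now has one outgoing and one incoming edge for each generator, so the vertices form a finite $F$-set $V$.

Every vertex has a type, and hence a label. The two types at the ends of any edge of $V$ also occur at the ends of an edge of $Z$ with the same name. By induction on length, $\ell(v\cdot\omega)=\tau(v)(\omega)$ for all $\omega$ of length at most $4g$, which gives (1). The loop spelling $r$ at a high point of $Z$ has no cut edge, which gives (2). The bounds on $t_P$ give (3), since $\frac23\cdot\frac34=\frac12$.
\end{proof}

We call $V$ a \emph{finite model} of $Z$. It is a system: let $p(v)$ be the center of the cell of $v$, and read $c(v,s)$ from the label of $v$. Since $Z$ is closed and $r$ has length $4g$, property (1) gives
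\begin{equation}\label{almost closed}
\ell(v\cdot r)=\ell(v)\quad\text{and}\quad c(v,r)=1\qquad(v\in V).
\end{equation}
Right translations are Lipschitz, so (1) also shows that if $Z$ is $\e$-good then $V$ is $(\e+C\delta)$-good, where $C\ge1$ depends only on $S$ and the metric.

\section{The Absorption Theorem}\label{sec:absorption}

A \emph{shuffle} is a measure-preserving bijection of $G$ that commutes with the left action of $\Gamma$ and maps each cell to itself. Let $U\subset G$ be a ball about $1$, with Haar measure scaled to have mass $1$. Let $\A$ be the group of measure-preserving bijections of $G\times U$ that commute with the left action of $\Gamma$ on the first coordinate. We regard shuffles as elements of $\A$, acting on the first coordinate, and likewise elements of $G$, acting by right translation.

\begin{theorem}[Absorption]\label{absorption}
For every $\e>0$ there is a ball $U$ such that the following holds when $\delta$ is sufficiently small. Suppose a shuffle $\eta_s$ is given for each $s\in\{a_1,b_1,a_g,b_g\}$. Then there are elements $s'\in\A$, for $s\in S$, such that:
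\begin{enumerate}
\item $s'=s\eta_s$ for $s\in\{a_1,b_1,a_g,b_g\}$.
\item $[a_1',b_1']\cdots[a_g',b_g']=1$.
\item The first coordinate of $(x,u)\cdot s'$ is within $\e$ of $xs$, for all $x$, $u$ and $s$.
\end{enumerate}
\end{theorem}

Call an element of $\A$ \emph{vertical} if it preserves the first coordinate. The vertical elements form a subgroup, which is normalized by $G$. Define $\Phi\in\A$ by
\[
(x,u)\cdot\Phi=(xu,u).
\]

\subsection{Factoring a shuffle}

\begin{lemma}\label{factor}
If $\delta$ is sufficiently small in terms of $U$, then every shuffle is a product of eight elements of $\A$, each of which is vertical or equal to $\Phi^{\pm1}$.
\end{lemma}

\begin{proof}
Let $U'\subset U$ be the concentric ball of half the measure, and let $\delta$ be less than the difference of the two radii. Write $q(x)$ for the center of the cell containing $x$. Then $x^{-1}q(x)U'\subset U$, so the $\Gamma$-invariant set
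\[
\Omega=\{(x,u): xu\in q(x)U'\}
\]
lies in $G\times U$ and contains exactly half of each fiber $\{x\}\times U$. In the coordinates $(x,xu)$, the measure is still a product of Haar measures, and $\Omega$ is the disjoint union of the products $Q\times qU'$, where $Q$ is a cell and $q$ is its center.

Let $\eta$ be a shuffle. Define $\sigma\in\A$ to be $\eta\times\id$ on each of these products, in these coordinates, and to be the identity outside $\Omega$. Since $\sigma$ preserves $xu$, the element $\nu=\Phi^{-1}\sigma\Phi$ is vertical.

Let $\rho$ be a vertical element that exchanges $\Omega$ with its complement. (Identify $U$ with $[0,1]$ as a measure space, and exchange the two halves of each fiber by the maps that preserve order and measure.) As a point is moved by $\sigma$, then $\rho$, then $\sigma$, it lies in $\Omega$ for exactly one of the two applications of $\sigma$. So $\sigma\rho\sigma$ acts on the first coordinate by $\eta$, and $\rho'=(\sigma\rho\sigma)^{-1}\eta$ is vertical. Thus
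\[
\eta=\Phi\,\nu\,\Phi^{-1}\rho\;\Phi\,\nu\,\Phi^{-1}\rho'.\qedhere
\]
\end{proof}

\subsection{Absorbing one factor}
Let $(a,b)$ be one of the pairs $(a_i,b_i)$. It freely generates a free subgroup of $\Lambda$. The elements
\[
t_1=aba^{-1},\qquad t_2=[a,b]a^{-1}
\]
are the conjugates of $b$ and $a^{-1}$ by $ab$, so they freely generate the same subgroup.

\begin{lemma}\label{horizontal}
There are smooth maps $h\mapsto a(h)$ and $h\mapsto b(h)$, from a neighborhood of $1\in G$ to $G$, such that $a(1)=a$, $b(1)=b$ and $[a(h),b(h)]=h[a,b]$.
\end{lemma}

\begin{proof}
The derivative of $(\xi,\zeta)\mapsto[e^\xi a,e^\zeta b][a,b]^{-1}$ at the origin is
\[
(\xi,\zeta)\mapsto(1-\Ad_{t_1})\xi+(1-\Ad_{t_2})\Ad_a\zeta .
\]
A vector orthogonal to its image under the Killing form is fixed by $\Ad_{t_1}$ and $\Ad_{t_2}$. It is therefore zero, since $t_1$ and $t_2$ are hyperbolic with different axes. So the derivative is surjective, and the implicit function theorem applies.
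\end{proof}

\begin{lemma}\label{vertical}
For every vertical $E\in\A$ there are vertical $\alpha,\beta\in\A$ such that $[\alpha a,\beta b]=E[a,b]$.
\end{lemma}

\begin{proof}
A vertical element $\alpha$ is the same as a measurable family of automorphisms $\alpha_y$ of $U$, indexed by $y\in Y=\Gamma\backslash G$. Expanding the commutator, we see that we must solve the equations
\begin{equation}\label{equations}
\alpha_y\,\beta_{ya}\,\alpha_{yt_1}^{-1}\,\beta_{yt_2a}^{-1}=E_y\qquad(y\in Y).
\end{equation}
For $\lambda\ne1$, the set of $x\in G$ with $x\lambda x^{-1}\in\Gamma$ is a countable union of cosets of the centralizer of $\lambda$, and so is null. Hence we may assume that $\Lambda$ acts freely on $Y$. Join each $y$ to $yt_1$ and to $yt_2$. The components of this graph are $4$-regular trees. There is one equation at each vertex and one unknown on each edge: $\alpha_{yt_1}$ occurs only in the equations at $y$ and $yt_1$, and $\beta_{yt_2a}$ occurs only in those at $y$ and $yt_2$. We can make the equation at a vertex true by changing the unknown on any one of its four edges.

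Put $N_0=Y$. For $n\ge1$, let $N_n\subset Y$ be a maximal set whose points are pairwise more than $2n$ apart in the graph. To obtain it measurably, cover $Y$ by countably many open sets with this separation property, and go through them in turn, adding every point that is more than $2n$ from those already chosen. Every point is within $2n$ of $N_n$. The translates of $N_n$ by the reduced words of length $n$ in $t_1,t_2$ are disjoint, so $N_n$ has measure at most $3^{-n}$.

Begin with all unknowns equal to the identity. At the start of stage $n\ge1$, the equations hold outside $N_{n-1}$. At each $y\notin N_n$ select the first edge, in a fixed order of $t_1^{\pm1},t_2^{\pm1}$, that leads closer to $N_n$. For $j=2n,2n-1,\dots,1$ in turn, repair every false equation at distance $j$ from $N_n$ by changing the unknown on its selected edge. The only other equations affected are at distance $j-1$. So at the end of the stage the equations hold outside $N_n$.

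All changes in stage $n$ take place on the selected paths from $N_{n-1}$ to $N_n$. The map that moves a point along its selected edge is piecewise a right translation, so it does not increase the measure of a set. The vertices of these paths thus form a set of measure at most $(2n+1)3^{1-n}$, which is summable. By Borel--Cantelli, for almost every $y$ the four unknowns at $y$ are eventually constant, and $y$ lies in only finitely many $N_n$. The eventual values are measurable and solve \eqref{equations}.
\end{proof}

\subsection{Absorbing the shuffles}

\begin{proof}[Proof of Theorem \ref{absorption}]
Define $a_1',b_1',a_g',b_g'$ by (1), and write $k_i=[a_i,b_i]$. The word $[a_g',b_g'][a_1',b_1']$ contains eight letters $\eta_s^{\pm1}$. Factor each of them by Lemma \ref{factor}, and move all elements of $\Lambda$ to the left. This gives
\[
[a_g',b_g'][a_1',b_1']=k_gk_1\,(T_2T_3\cdots T_{g-1})^{-1},
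\]
where each $T_i$ is vertical or is a conjugate of $\Phi^{\pm1}$ by an element of $\Lambda$. There are $64\le g-2$ factors, which we pad with identities if necessary. Put
\[
E_i=(k_2\cdots k_{i-1})^{-1}\,T_i\,(k_2\cdots k_{i-1})\qquad(2\le i\le g-1).
\]
We choose $a_i',b_i'$ so that $[a_i',b_i']=E_ik_i$, as follows.

If $E_i$ is vertical, take $a_i'=\alpha a_i$ and $b_i'=\beta b_i$ from Lemma \ref{vertical}. These act on the first coordinate exactly as $a_i$ and $b_i$ do.

Otherwise $(x,u)\cdot E_i=(xh_u,u)$ with $h_u=\lambda^{-1}u^{\pm1}\lambda$, where $\lambda$ belongs to a finite subset of $\Lambda$ that does not depend on $U$, on $\delta$ or on the shuffles. So $h_u$ is as close to $1$ as we like if $U$ is small. Using Lemma \ref{horizontal}, put
\[
(x,u)\cdot a_i'=(x\,a_i(h_u),u),\qquad (x,u)\cdot b_i'=(x\,b_i(h_u),u).
\]
These are right translations for each fixed $u$, so they belong to $\A$.

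Choose $U$ so small that these last maps are defined and satisfy (3). Then take any $\delta\le\e$ that is small enough for Lemma \ref{factor}. A shuffle moves points by at most $\delta$, so (3) holds for every generator. Finally, $E_2k_2\cdots E_{g-1}k_{g-1}=T_2\cdots T_{g-1}\,k_2\cdots k_{g-1}$, and so
\[
[a_g',b_g'][a_1',b_1'][a_2',b_2']\cdots[a_{g-1}',b_{g-1}']=k_gk_1k_2\cdots k_{g-1}=1 .
\]
This is a cyclic rearrangement of (2).
\end{proof}

\section{Closing up and the main theorem}\label{sec:closing}

\subsection{Absorption for finite sets}
We need a finite counterpart of Lemma \ref{vertical}.

\begin{lemma}\label{finite handle}
Let $\pi\colon W\to V$ be an equivariant map between finite sets on which the free group $\langle a,b\rangle$ acts. Let $\kappa$ be a permutation of $W$ such that $\pi(y\cdot\kappa)=\pi(y)\cdot[a,b]$ for all $y\in W$. Then there is an action of $\langle a,b\rangle$ on $W\times\{0,1\}$ for which $(y,j)\mapsto\pi(y)$ is equivariant and $[a,b]$ acts by $\kappa\times\id$.
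\end{lemma}

\begin{proof}
We may assume that $V$ is a single orbit, so that the fibers of $\pi$ have a common size $n$. View $\langle a,b\rangle$ as the fundamental group of a one-holed torus, based on the boundary, with boundary loop $[a,b]$. Then $V$ is the fiber of a connected finite cover $\Sigma$, which has positive genus by the Riemann--Hurwitz formula. The permutation $\kappa$ describes an $n$-sheeted cover of $\partial\Sigma$. It suffices to extend two disjoint copies of this cover over $\Sigma$, because the monodromy of the resulting cover of the one-holed torus is then the required action.

The only relation in the standard presentation of $\pi_1(\Sigma)$ equates the product of the boundary loops with a nonempty product of commutators. So it is enough that the product of the boundary monodromies be a commutator of permutations of $\{1,\dots,n\}\times\{0,1\}$. This product has the form $\sigma_0\sigma_1$, where $\sigma_j$ acts by one and the same permutation on copy $j$ and trivially on the other copy. As $\sigma_1$ has the cycle type of $\sigma_0^{-1}$, we have $\sigma_1=t\sigma_0^{-1}t^{-1}$ for some $t$. Hence $\sigma_0\sigma_1=[\sigma_0,t]$.
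\end{proof}

\subsection{Constructing a finite closed system}

\begin{theorem}\label{finite closed}
For every $\e>0$ and $x_0\in G$ there is a finite closed $\e$-good system $X$ such that some point of $\Gamma\times X$ has position within $\e$ of $x_0$.
\end{theorem}

\begin{proof}
We may assume $\e\le\e_0$. Choose the horoballs to miss the closed unit ball about $x_0o$. Choose $U$, and then $\delta\le\e/(2C)$, as in Theorem \ref{absorption} applied with $\e/2$. Fix cells as in Section \ref{sec:cells}.

\head{Step 1: Make two handles permute finitely many small sets.}
Let $V$ be a finite model of the standard system $D$ with its basic labeling, and let $w$ be as in Theorem \ref{model}. By part (3) of that theorem, for each $i\in\{1,g\}$ we can choose pairwise disjoint sets
\[
A^i_v\subset\{z\in D:\ell(z)=\ell(v)\}\qquad(v\in V),
\]
each of measure $w$, so that the two families together cover the low part of $D$. Indeed, identify the set of points having a given label with an interval, and lay out one family from each end. If the label is low, each family covers at least half of the interval. This is the reason for using two handles.

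Let $i\in\{1,g\}$ and $s\in\{a_i,b_i\}$. As $(\gamma,v)$ ranges over $\Gamma\times V$, the sets $\gamma A^i_vs\subset G$ are pairwise disjoint, and so are the sets $\gamma\,c(v,s)A^i_{v\cdot s}$. Corresponding sets have equal measure. They also lie in the same cell, by the definition of the basic label and Theorem \ref{model}(1). So there is a shuffle $\eta_s$ carrying each set of the first family onto the corresponding set of the second: define it in each cell of $D$, and extend equivariantly. Thus $s\eta_s$ maps $A^i_v$ onto $c(v,s)A^i_{v\cdot s}$.

\head{Step 2: Restore the relation on the measure space.}
Apply Theorem \ref{absorption} to these four shuffles. Put $Z=D\times U$, with position the first coordinate, and let each $s\in S$ act on $\Gamma\times Z=G\times U$ by $s'$. Then $Z$ is a closed $\e/2$-good Haar system. For $i\in\{1,g\}$, $s\in\{a_i,b_i\}$ and $v\in V$, we have
\begin{equation}\label{atoms}
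(A^i_v\times U)\cdot s=A^i_{v\cdot s}\times U,
\qquad c(z,s)=c(v,s)\quad\text{for }z\in A^i_v\times U .
\end{equation}

\head{Step 3: Take a second finite model.}
Add to the basic label of $z\in Z$ the list of those sets $A^i_v\times U$ that contain $z$. Let $V'$ be a finite model for this labeling. It is $\e$-good. For $i\in\{1,g\}$, let $W_i\subset V'$ consist of the points whose label lists some $A^i_v\times U$, and let $\pi_i\colon W_i\to V$ record this $v$. By \eqref{atoms} and Theorem \ref{model}(1), the set $W_i$ is invariant under $\langle a_i,b_i\rangle$, the map $\pi_i$ is equivariant for this group, and
\begin{equation}\label{pullback}
p(y)=p(\pi_i(y)),\qquad c(y,s)=c(\pi_i(y),s)
\qquad(y\in W_i,\ s\in\{a_i,b_i\}).
\end{equation}

By \eqref{almost closed}, the relator $r$ acts on $\Gamma\times V'$ as $\id\times e$, where $e$ is a permutation of $V'$ that preserves labels. Every point outside $W_1\cup W_g$ is high, and so is fixed by $e$. Let $e_1$ agree with $e$ on $W_1$, let $e_g$ agree with $e$ off $W_1$, and extend each by the identity. Then $e=e_1e_g$, and $e_i$ is supported in $W_i$ and preserves the fibers of $\pi_i$.

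\head{Step 4: Restore the relation on the finite set.}
Let $X=V'\times\{0,1\}$ be two copies of the system $V'$. We keep $p$ and $c$, but for $i\in\{1,g\}$ we replace the action of $a_i$ and $b_i$ on $W_i\times\{0,1\}$ by the one given by Lemma \ref{finite handle}, applied to $\pi_i$ and to
\[
\kappa=e_1^{-1}[a_1,b_1]\quad\text{on }W_1,\qquad
\kappa=[a_g,b_g]e_g^{-1}\quad\text{on }W_g .
\]
The new action and the old one cover the same action on $V$. By \eqref{pullback}, the position of the image of a point under a generator has not changed, so $X$ is $\e$-good.

Also by \eqref{pullback}, the value of $c(\,\cdot\,,[a_i,b_i])$ at a point over $y\in W_i$ is $c(\pi_i(y),[a_i,b_i])$, for the old action and for the new one. Let $e_i$ act on $\Gamma\times V'\times\{0,1\}$ through the middle coordinate. It follows that on all of $\Gamma\times X$ the new first commutator is $e_1^{-1}$ followed by the old one, and the new last commutator is the old one followed by $e_g^{-1}$. So $r$ now acts on $\Gamma\times X$ as $e_1^{-1}\,e\,e_g^{-1}=1$, and $X$ is closed.

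Finally, some cell meets the $\delta$-ball about $x_0$. This cell is low, so by Theorem \ref{model}(3) its center is the position of a point of $\Gamma\times X$. The center is within $2\delta\le\e$ of $x_0$.
\end{proof}

\subsection{The surface subgroup}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K>1$, and let $\Pi,\Pi'$ be planes at positive distance. Choose $x_0\in G$ so that $x_0\HH^2$ is the perpendicular bisector of the shortest segment from $\Pi$ to $\Pi'$. Let $0<\theta\le K-1$, and take $\e\le\theta$ as in Theorem \ref{straighten}. Let $X$ and $\tilde z\in\Gamma\times X$ be the system and the point given by Theorem \ref{finite closed}. Put $\phi(\lambda)=p(\tilde z\cdot\lambda)$, and let $f$ be the map that Theorem \ref{straighten} gives for $\phi$.

The stabilizer $\Lambda_0<\Lambda$ of the image of $\tilde z$ in $X$ has finite index, so it is the Fuchsian group of a closed surface. For $\lambda_0\in\Lambda_0$ we have $\tilde z\cdot\lambda_0=\gamma\tilde z$ for some $\gamma\in\Gamma$. Then $\phi(\lambda_0\lambda)=\gamma\phi(\lambda)$ for all $\lambda$, and so $f\circ\lambda_0\circ f^{-1}=\gamma$. Hence $f\Lambda_0f^{-1}$ is a $K$-quasi-Fuchsian surface subgroup of $\Gamma$.

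Its limit set is $f(\partial\HH^2)$. Since $d(\phi(1),x_0)\le\theta$, part (3) of Theorem \ref{straighten} shows that $f\to x_0$ uniformly on $\partial\HH^3$ as $\theta\to0$. So for small $\theta$ the limit set lies in the open annulus between $\partial\Pi$ and $\partial\Pi'$, and is homotopic there to the core circle $x_0\partial\HH^2$. It therefore separates $\partial\Pi$ from $\partial\Pi'$.
\end{proof}

\begin{remark}
The dimension of $\HH^3$ mattered only in Lemma \ref{visits}. That proof breaks down for a noncocompact lattice in $\PSL_2(\R)$, where the cusps decay like $e^{-t}$, and indeed such a lattice has no closed surface subgroups. For a cocompact lattice in $\PSL_2(\R)$ the lemma is vacuous and the rest of the argument is unchanged. It then gives the Ehrenpreis conjecture, first proved by Kahn and Markovic \cite{KM2}.
\end{remark}

\appendix
\section{Perturbations are nearly isometric}

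We use the standard fact that an orientation-preserving $L$-bilipschitz diffeomorphism of $\HH^3$ extends continuously to a $K(L)$-quasiconformal homeomorphism of $\partial\HH^3$, where $K(L)\to1$ as $L\to1$; see \cite[Chapter 2]{McMullen}.

\begin{proof}[Proof of Theorem \ref{straighten}]
Work in the hyperboloid model $\HH^2\subset\HH^3\subset\R^{3,1}$, on which $G$ acts linearly. Choose a smooth, compactly supported function $\chi\ge0$ on $\HH^2$ with $\sum_{\lambda}\chi(\lambda^{-1}z)=1$. For $z\in\HH^2$, let $f_\phi(z)\in\HH^3$ be the normalization of the timelike vector
\[
\sum_{\lambda\in\Lambda}\chi(\lambda^{-1}z)\,\phi(\lambda)\lambda^{-1}z .
\]
Reindexing the sum shows that, for $x\in G$ and $\lambda_0\in\Lambda$,
\begin{equation}\label{natural}
\text{if }\psi(\lambda)=x\,\phi(\lambda_0\lambda)\text{ for all }\lambda,
\text{ then }f_\psi=x\circ f_\phi\circ\lambda_0 .
\end{equation}
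Here $\psi$ is an $\e$-perturbation whenever $\phi$ is.

Suppose that $\phi(1)=1$. For each $\lambda$ we have $\phi(\lambda)\to\lambda$ as $\e\to0$, uniformly in $\phi$. Only finitely many terms of the sum are nonzero on a given compact set, so on that set $f_\phi$ converges in $C^2$ to the inclusion of $\HH^2$, uniformly in $\phi$. Apply this to a compact set whose $\Lambda$-translates cover $\HH^2$, and use \eqref{natural} with $x=\phi(\lambda_0)^{-1}$. We conclude that for small $\e$ and every $\e$-perturbation $\phi$, the map $f=f_\phi$ is an immersion satisfying (1). Moreover, if $n\colon\HH^2\to\R^{3,1}$ is its oriented unit normal, then
\[
|df(\xi)|=1+o(1),\qquad |dn(\xi)|=o(1)\qquad\text{as }\e\to0,
\]
uniformly in $\phi$ and in the unit tangent vector $\xi$ of $\HH^2$.

Let $n_0$ be the oriented unit normal of $\HH^2$. Extend $f$ to $\HH^3$ by
\[
f(z\cosh t+n_0\sinh t)=f(z)\cosh t+n(z)\sinh t .
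\]
In the coordinates $(z,t)$, the hyperbolic metric and its pullback by $f$ are
\[
dt^2+\cosh^2t\;|dz|^2
\qquad\text{and}\qquad
dt^2+\cosh^2t\;|df+\tanh t\;dn|^2 .
\]
Both $df$ and $dn$ take values in the tangent plane of the immersed surface, so the ratio of these metrics tends to $1$ uniformly. Thus, for small $\e$, the map $f$ is a local diffeomorphism whose pullback metric is complete. It is therefore a covering of $\HH^3$, and hence a diffeomorphism. It preserves orientation, and its bilipschitz constant tends to $1$ as $\e\to0$. The extension still satisfies \eqref{natural}, which gives (2).

The first part of (3) follows from the fact quoted above. For the second, the maps $\phi(1)^{-1}\circ f$ are uniformly bilipschitz, and they converge to the identity on compact sets as $\e\to0$, uniformly in $\phi$. By the Morse lemma, their boundary values converge uniformly to the identity.
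\end{proof}

\end{document}
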